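\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem*{conj}{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\G}{\mathcal G}
\newcommand{\Oo}{\mathcal O}
\newcommand{\M}{\mathfrak M}
\newcommand{\one}{\mathbf 1}

\title{Lattice points with two prime coordinates.\\ The Cauchy law and the case of thin orbits.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the points of $\Z^2$ with two prime coordinates through the geodesic trajectory, or continued fraction, attached to them. We show that the deep cusp excursions of a random pair of primes $(p,q)$ converge to a Poisson process, and deduce a Cauchy law for the Dedekind sum $s(p,q)$. The bilinear estimate behind this result saves a power, so it also applies to trajectories confined to a thin set. With it we prove the $\SL$ analogue of Dirichlet's theorem, conjectured by Bourgain, Gamburd and Sarnak, for every subgroup or submonoid of $\SL(\Z)$ whose critical exponent exceeds an absolute constant $\delta_0<1$. In particular, infinitely many fractions with prime numerator and prime denominator have partial quotients bounded by an absolute constant.
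\end{abstract}
\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Les excursions profondes associ\'ees \`a un couple al\'eatoire de nombres premiers convergent vers un processus de Poisson, d'o\`u une loi de Cauchy pour les sommes de Dedekind. La m\^eme estimation bilin\'eaire donne l'analogue du th\'eor\`eme de Dirichlet conjectur\'e par Bourgain, Gamburd et Sarnak, lorsque l'exposant critique est assez proche de $1$.
\end{abstract}

\section{Introduction}

This paper concerns the prime points of an orbit. The question goes back to Dirichlet, whose theorem answers it for groups of translations of $\Z$.

Let $S$ be a submonoid of $\SL(\Z)$, for instance a subgroup. Let $v_0\in\Z^2$ be primitive and let $\Oo=Sv_0$. With $\|\cdot\|$ the largest absolute value of an entry, put
$$N(\Oo,X)=\#\{v\in\Oo:\ \|v\|\le X,\ |v_1|\text{ and }|v_2|\text{ are prime}\},$$
$$\delta(S)=\limsup_{T\to\infty}\frac{\log\#\{g\in S:\|g\|\le T\}}{2\log T}.$$
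For a group, $\delta(S)$ is the critical exponent. We call $\Oo$ \emph{admissible} if for every $r$ it contains a vector with $v_1v_2$ coprime to $r$. This is necessary for the prime points to be Zariski dense.

\begin{conj}[Bourgain, Gamburd and Sarnak \cite{BGS}]
If $S$ is a non-elementary subgroup and $\Oo$ is admissible, the points of $\Oo$ with two prime coordinates are Zariski dense in the plane.
\end{conj}

The affine sieve of \cite{BGS} gives points at which $v_1v_2$ has a bounded number of prime factors. For $\delta(S)$ close to $1$, Bourgain and Kontorovich \cite{BK1} make \emph{one} coordinate prime. We know of no finitely generated non-elementary group without parabolic elements for which two primes have been obtained. Our main result is the following.

\begin{theorem}\label{thin}
There is an absolute constant $\delta_0<1$ such that, if $\delta(S)>\delta_0$ and $\Oo$ is admissible, then
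$$N(\Oo,X)\ge X^{2\delta(S)-o(1)}\qquad(X\to\infty).$$
In particular the conjecture holds whenever $\delta(S)>\delta_0$.
\end{theorem}

The best known example comes from Zaremba's problem. Bourgain and Kontorovich \cite{BK2} proved that infinitely many primes are denominators of fractions with absolutely bounded partial quotients. The recent preprints of Shkredov \cite{Sh} and Zhang \cite{Zh} reach every prime and every integer respectively. These results do not give a prime numerator. Let $\delta_M$ be the Hausdorff dimension of the set of reals with partial quotients at most $M$.

\begin{cor}\label{zar}
For every sufficiently large $M$, there are $X^{2\delta_M+o(1)}$ pairs of primes $p<q\le X$ such that $p/q$ has a continued fraction with all partial quotients at most $M$.
\end{cor}

Our passage from a Poisson limit to a Cauchy law, in Theorem \ref{cauchy} below, follows Trevisan's work \cite{Tr} on lattice points in a parallelogram, which builds on Dolgopyat and Fayad \cite{DF}. There the error term is read along a geodesic in the space of lattices. Non-resonant terms are removed by a second moment in a free variable. The remaining terms are deep cusp excursions, whose phases become independent of their sizes, and their Poisson limit gives a Cauchy law.

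For a vector $(p,q)$ the excursions are the partial quotients of $p/q$, and Corollary \ref{zar} concerns trajectories with no deep excursion. It is natural to begin with the typical trajectory of a pair of primes. The role of the error term is then played by the Dedekind sum $s(p,q)=\sum_{k\bmod q}((k/q))((kp/q))$. If $p/q=[0;a_1,\dots,a_n]$, the Barkan--Hickerson formula \cite{Hi} gives
\begin{equation}\label{hick}
12\,s(p,q)=\sum_j(-1)^{j+1}a_j+O(1).
\end{equation}
Vardi \cite{Va} proved a Cauchy law for $s$ over all coprime pairs. For general sets of numerators and denominators, Banks and Shparlinski \cite{BS} studied its fractional parts. We prove the next theorem before Theorem \ref{thin}.

\begin{theorem}\label{cauchy}
Let $(p,q)$ be uniform among the pairs of primes $p<q\le X$. As $X\to\infty$, the points $\Xi_j=(-1)^{j+1}(\log X)/a_j$ converge in law to a Poisson process on $\R$ of intensity $6/\pi^2$, and $2\pi s(p,q)/\log X$ converges to the standard Cauchy law.
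\end{theorem}

The new step is the elimination of the non-resonant part of the primes, Proposition \ref{key}. Its proof is a simple case of the degree lowering of Peluse and Prendiville \cite{PP}. Green and Sawhney \cite{GS} use related differencing for two prime variables. Theorem \ref{thin} combines this proposition with an independence statement for phases and sizes; it does not use the Poisson limit itself. Writing a thin orbit as a product set is the method of \cite{BK1,BK2}.

Sections 2 and 3 contain preliminaries. Section 4 proves Proposition \ref{key} and Theorem \ref{cauchy}. Section 5 proves Theorem \ref{thin} and Corollary \ref{zar}, and Section 6 concludes.

\section{Probabilistic preliminaries}

Convergence of point processes on $\R$ refers to the vague topology.

\begin{lemma}\label{poi}
If $\{\Xi_i\}$ is a Poisson process on $\R$ of intensity $C$, then $\sum_{|\Xi_i|\le1/\epsilon}1/\Xi_i$ converges in law, as $\epsilon\to0$, to $\pi C$ times a standard Cauchy variable.
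\end{lemma}
\begin{proof}
The characteristic function is $\exp(-2C\int_0^{1/\epsilon}(1-\cos(u/\xi))\,d\xi)$, which tends to $e^{-\pi C|u|}$.
\end{proof}

Write $a_j$ and $p_j/q_j$ for the partial quotients and convergents of $x\in(0,1)$. Under the Lebesgue measure or the Gauss measure, the theorems of Kuzmin and L\'evy (see \cite{IoK}) give $\rho<1$ with
\begin{equation}\label{kuz}
\Pp(a_{j+l}=a\mid a_1,\dots,a_j)=(1+O(\rho^l))\log_2\Big(1+\frac1{a(a+2)}\Big)\qquad(j\ge0,\ l\ge1),
\end{equation}
and $j^{-1}\log q_j\to\pi^2/(12\log2)$ almost surely. Since $|x-p_j/q_j|<1/(q_jq_{j+1})$, we also have
\begin{equation}\label{gap}
\mathrm{Leb}\{x:\text{ no }q_j\text{ lies in }(U,LU]\}\le 2/L\qquad(U,L\ge1).
\end{equation}
The next statement is classical in substance. We prove it in the form that we need.

\begin{prop}\label{leb}
Let $x$ be uniform, $\ell\to\infty$ and $\log U\sim\ell$. Let $m$ be the first index with $q_m\ge U$. The points $\Xi_j=(-1)^{j+1}\ell/a_j$, $j\le m$, converge to a Poisson process of intensity $6/\pi^2$, and $\sum_{j\le m}1/\Xi_j$ converges to $6/\pi$ times a standard Cauchy variable.
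\end{prop}
\begin{proof}
Let $m_0=\lfloor12\pi^{-2}\ell\log2\rfloor$. The Gauss measure of $\{a_j\ge\ell/\xi\}$ is asymptotic to $\xi/(\ell\log2)$. By \eqref{kuz}, the joint factorial moments of the numbers of $\Xi_j$, $j\le m_0$, in disjoint bounded intervals converge to those of the stated process. Since $m/m_0\to1$ in probability, the same limit holds for $j\le m$.

It remains to discard the terms with $a_j<\epsilon\ell$, and for this we may use the Gauss measure. Let $Y_j$ be $a_j\one_{a_j<\epsilon\ell}$ minus its mean. The means cancel in pairs in the alternating sum, up to $O(\log\ell)$. With $\mathcal F_j=\sigma(a_1,\dots,a_j)$, write
$$Y_j=\sum_{0\le l<j}\big(\E[Y_j|\mathcal F_{j-l}]-\E[Y_j|\mathcal F_{j-l-1}]\big).$$
For each $l$ the summands are martingale differences in $j$, of $L^2$ norm $O(\rho^l\sqrt{\epsilon\ell})$. By Doob's inequality, $\max_{n\le2m_0}|\sum_{j\le n}(-1)^jY_j|$ has $L^2$ norm $O(\sqrt\epsilon\,\ell)$. Let $\ell\to\infty$, then $\epsilon\to0$, and apply Lemma \ref{poi}.
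\end{proof}

\section{Preliminaries on lattices and primes}

\begin{defi}
A matrix of $\SL(\Z)$ is $B$-balanced if its entries are positive and their ratios are at most $B$.
\end{defi}

\begin{lemma}\label{count}
(a) A convex set of area $A$, symmetric about $0$, contains $O(1+A)$ primitive vectors. A $B$-balanced matrix is determined by one row, or by one column, up to $O_B(1)$ choices.

(b) Among the pairs of $B$-balanced matrices of norm at most $N$, $O_B(N^2/\|z\|)$ satisfy $\gamma'\gamma^{-1}=z$.

(c) Among the same pairs, $O_B(N^{2+o(1)}(1+N^2/r^3))$ satisfy $\gamma\equiv\gamma'\pmod r$.
\end{lemma}
\begin{proof}
(a) If the primitive vectors are collinear there are at most two, and otherwise Pick's formula applies. One column determines the other up to an integer multiple of the first, and likewise for rows.

(b) We may assume $\|z\|\le N^2$. The first column of $\gamma$ lies in $\{\|u\|\le N,\ \|zu\|\le N\}$, which has area $O(N^2/\|z\|)$.

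(c) This is the count of Sarnak and Xue \cite{SX}. If $z=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\equiv I\pmod r$, then $a+d\equiv2\pmod{r^2}$. Choose $a$, then $a+d$, then factor $bc=ad-1$. This gives $O(R^{o(1)}(R/r)(1+R/r^2))$ matrices $z\ne I$ of norm at most $R$, the case $ad=1$ included. Now sum (b) over $z$.
\end{proof}

Put $e(x)=e^{2\pi ix}$, $\hat f(\theta)=\sum f(n)e(-n\theta)$ and $D_H(\theta)=H^{-1}\sum_{0\le k<H}e(k\theta)$. Let $c_r$ be the Ramanujan sum, and set
$$\kappa_{Q,H}(n)=\frac{\one_{0\le n<H}}H\sum_{r\le Q}c_r(n),\qquad
\M(Q,H)=\bigcup_{1\le r\le Q}\{\theta\in\R/\Z:\ \mathrm{dist}(r\theta,\Z)\le1/H\}.$$
The set $\M(Q,H)$ has measure at most $2Q/H$.

\begin{lemma}\label{kernel}
(a) If $H\ge Q^5$, then $\hat\kappa_{Q,H}=O(1)$ everywhere and $\hat\kappa_{Q,H}=1+O(1/Q)$ on $\M(Q,QH)$.

(b) If $\theta\notin\M(Q,H)$, the average of $|D_H(d\theta-\psi)|^2$ over at least $Q$ consecutive integers $d$ is $O(1/Q)$, uniformly in $\psi$.
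\end{lemma}
\begin{proof}
(a) $\hat\kappa_{Q,H}(\theta)$ is the sum of $D_H(j/r-\theta)$ over the reduced fractions with $r\le Q$. These are $Q^{-2}$-separated, so all but the nearest contribute $O(Q^4/H)$ in total. On $\M(Q,QH)$ the nearest contributes $1+O(1/Q)$.

(b) Any $Q$ consecutive multiples of $\theta$ are $1/H$-separated, so they contribute $O(1)$.
\end{proof}

Let $\lambda(n)=\log n$ if $n$ is a prime in $(\sqrt X,X]$, and $\lambda(n)=0$ otherwise. With $W=\prod_{p<P}p$, let $\lambda_P(n)=\frac W{\varphi(W)}\one_{(n,W)=1}\one_{1\le n\le X}$. We use the following known results, in which $c_0\in(0,1/10]$ is absolute.
\begin{itemize}
\item[(P1)] (Vinogradov; see \cite[Ch.~25]{Da}.) If $(j,r)=1$ and $|\theta-j/r|\le r^{-2}$, then $\hat\lambda(\theta)\ll(Xr^{-1/2}+X^{4/5}+(Xr)^{1/2})\log^4X$.
\item[(P2)] (The $U^2$ case of \cite{TT}.) For $A>0$ and $2\le P\le\exp((\log X)^{1/10})$, we have $\sup|\hat\lambda-\hat\lambda_P|\ll_AX((\log X)^{-A}+P^{-c_0})$.
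\item[(P3)] (Gallagher; see \cite[Lemma 4.3]{MV}.) Let $\exp(\sqrt{\log X})\le R\le X^{c_0}$, and let $I\subset[1,X]$ be an interval of length at most $X/R$. Then $\sum_\chi|\sum_{p\in I}\chi(p)\log p|\ll X/R$, where $\chi$ runs over the primitive characters of conductor at most $R$.
\item[(P4)] (Hoheisel's theorem; see \cite[Ch.~IX]{Pr}.) For fixed coprime $u,r$ and $x^{1-c_0}\le H\le x$, the sum of $\log p$ over the primes $p\equiv u\pmod r$ in $(x-H,x]$ is asymptotic to $H/\varphi(r)$.
\end{itemize}

\begin{lemma}\label{sharp}
Fix $0<\eta\le c_0/200$. Put $Q=\lfloor X^{11\eta}\rfloor$, $H=\lfloor X/Q^2\rfloor$, $\lambda^\sharp=\lambda*\kappa_{Q,H}$ and $\lambda^\flat=\lambda-\lambda^\sharp$. Then
$$\sup|\widehat{\lambda^\flat}|\ll XQ^{-1/2}\log^4X\qquad\text{and}\qquad\sup|\lambda^\sharp|\le X^{o(1)}.$$
\end{lemma}
\begin{proof}
On $\M(Q,QH)$ the first bound follows from Lemma \ref{kernel}(a). Elsewhere Dirichlet's approximation theorem gives a denominator $Q<r\le QH$, and (P1) applies.

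For the second bound let $c_\chi(m)=\sum_{j\bmod r}\chi(j)e(jm/r)$. If $p\nmid r$, then
$$c_r(m-p)=\frac1{\varphi(r)}\sum_{\chi\bmod r}\chi(-p)\,c_{\bar\chi}(1)\,c_\chi(m).$$
Let $\chi$ have conductor $r^*$ and write $r=r^*s$. The Gauss sum $c_{\bar\chi}(1)$ vanishes unless $s$ is squarefree and coprime to $r^*$. In that case $|c_{\bar\chi}(1)c_\chi(m)|\le r^*|c_s(m)|\le r^*(s,m)$. So, for $1\le m\le2X$,
$$|\lambda^\sharp(m)|\le\frac1H\sum_{\substack{\chi\text{ primitive}\\ r^*\le Q}}\frac{r^*}{\varphi(r^*)}\Big|\sum_{m-H<n\le m}\chi(n)\lambda(n)\Big|\ \sum_{s\le Q}\frac{(s,m)}{\varphi(s)}.$$
This is at most $X^{o(1)}$, by (P3) with $R=Q^2$ and the divisor bound.
\end{proof}

\section{Study of $s(p,q)$}

\subsection{Setting of the problem}

Let $0<v_1<v_2$. After $k$ steps of Euclid's algorithm we have
$$v=\gamma_kw,\qquad\gamma_k=\begin{pmatrix}p_{k-1}&p_k\\q_{k-1}&q_k\end{pmatrix},$$
and the later partial quotients are those of $w_1/w_2$. We show that $w$ cannot distinguish primes from integers without small prime factors.

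\subsection{Elimination of the non-resonant terms}

\begin{prop}\label{key}
Let $B,Y\ge2$, let $Z\ge Y^7$ be an integer and put $N=YZ$. Let $\mathcal B$ be the set of matrices of $\SL(\Z)$ with entries in $[Y/B,Y]$. Let $\alpha,\beta:\Z\to\mathbb C$ be bounded by $1$, with $\alpha$ supported in $[1,2N]$ and $\sup|\hat\alpha|\le NY^{-5}$. Let $F(v)=\alpha(v_1)\beta(v_2)$ or $F(v)=\beta(v_1)\alpha(v_2)$. Then, for all $|f|\le1$ and all $g$,
$$\sum_{\gamma\in\mathcal B}\ \sum_{w\in[1,Z]^2}f(\gamma)g(w)F(\gamma w)\ll_B\|g\|_2\,ZY^{2-1/48}.$$
\end{prop}

A second moment in $w$ produces four linear forms in two variables, which Fourier coefficients alone do not control. They do control them on average, because the two diagonal entries of $\gamma'\gamma^{-1}$ vary independently.

\begin{proof}
By symmetry take $F(v)=\alpha(v_1)\beta(v_2)$. We may assume that $Y$ is large. In this proof $\E$ is the average over $w\in[1,Z]^2$, and $\E_h$, $\E_k$, \dots\ are averages over other variables. For $\gamma,\gamma'\in\mathcal B$ put
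$$\binom xy=\gamma w,\qquad\binom{x'}{y'}=\gamma'w,\qquad z=\gamma'\gamma^{-1}=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad\phi=\E\,\alpha(x)\beta(y)\overline{\alpha(x')\beta(y')}.$$
We have $\|z\|\le Y^2$ and $|\mathcal B|\ll Y^2$. By the Cauchy--Schwarz and H\"older inequalities it suffices to prove
\begin{equation}\label{goal}
Y^{-4}\sum_{\gamma,\gamma'}|\phi|^4\ll Y^{-1/6}.
\end{equation}

$\bullet$ \emph{Multiplicities.} Call a pair good if $|b|\ge Y^{11/6}$ and $c\ne0$. Up to sign, $b$ is the determinant of the two first rows and $c$ that of the two second rows. By Lemma \ref{count}(a), $O(Y^{4-1/6})$ pairs are not good, and we discard them.

By Lemma \ref{count}(b), each $z$ comes from $O(Y^{1/6})$ good pairs. Since $ad\equiv1\pmod b$, each $(a,b)$ comes from $O(Y^{1/3})$ good pairs. Since $bc=ad-1\ne0$, each $(a,d)$ comes from $O(Y^{1/6+o(1)})$ good pairs.

$\bullet$ \emph{Differencing.} Let $H=\lfloor Z/Y^2\rfloor$. Shifting $(x,y)$, or $(x',y')$, by an integer vector of norm at most $H$ shifts $w$ by $O(YH)$. It therefore changes the average of a bounded function by $O(1/Y)$.

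The shift $x\mapsto x+h$ with $y$ fixed sends $(x',y')$ to $(x'+ah,y'+ch)$. Average over $0\le h<H$ and remove $\beta(y)$ by Cauchy--Schwarz. With $A_h(n)=\alpha(n+h)\overline{\alpha(n)}$ we get
$$|\phi|^2\ll\E_{|h|<H}\big|\E\,A_h(x)\overline{A_{ah}(x')}\,\overline{\beta(y'+ch)}\beta(y')\big|+Y^{-1}.$$
The shift $x'\mapsto x'+k$ with $y'$ fixed sends $x$ to $x+dk$. A second application of Cauchy--Schwarz gives
$$|\phi|^4\ll\E_{|h|<H}\E\,G(x,x')+Y^{-1},\qquad G(m,n)=\big|\E_{0\le k<H}A_h(m+dk)\overline{A_{ah}(n+k)}\big|^2.$$
Write $G(m,n)=\langle\mathbf A(m),\mathbf B(n)\rangle$, where the inner product is the average over $0\le k,k'<H$ and
$$\mathbf A(m)=\big(A_h(m+dk)\overline{A_h(m+dk')}\big)_{k,k'},\qquad\mathbf B(n)=\big(A_{ah}(n+k)\overline{A_{ah}(n+k')}\big)_{k,k'}.$$
These vectors have length at most $1$. The function $\mathbf B$ is supported on $O(N)$ integers and depends only on $(a,h)$. The shift $y\mapsto y+l$ with $x$ fixed gives
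\begin{equation}\label{shift}
\E\,G(x,x')=\E\,\langle\mathbf A(x),\E_{0\le l<H}\mathbf B(x'+bl)\rangle+O(1/Y).
\end{equation}
Let $Q=\lfloor Y^{2/3}\rfloor$ and $H_1=\lfloor H/Q\rfloor$, so that $H_1\ge\max(Q^5,Y^2)$. In \eqref{shift} split $\mathbf B$ into $\mathbf B^\sharp=\mathbf B*\kappa_{Q,H_1}$ and $\mathbf B^\flat=\mathbf B-\mathbf B^\sharp$.

$\bullet$ \emph{Contribution of $\mathbf B^\flat$.} The first row of $\gamma'$ is primitive and of size $\asymp Y$, so $x'$ takes each value with probability $O(1/N)$. By Parseval's formula, the square of the contribution is
$$\ll\frac1N\int_0^1|1-\hat\kappa_{Q,H_1}(\theta)|^2\,|D_H(b\theta)|^2\,|\hat{\mathbf B}(\theta)|^2\,d\theta.$$
For fixed $(a,h)$ its average over $|b|\le Y^2$ is $O(1/Q)$. This follows from Lemma \ref{kernel}(a) on $\M(Q,H)$ and from Lemma \ref{kernel}(b) elsewhere. Given the multiplicity of $(a,b)$, the contribution to \eqref{goal} is $O((Y^{1/3}/Q)^{1/2})=O(Y^{-1/6})$.

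$\bullet$ \emph{Contribution of $\mathbf B^\sharp$.} Since $G\ge0$ and $|\kappa_{Q,H_1}|\le Q^2/H_1$, this is at most
$$Q^2\,\E\,\E_l\,\E_{0\le j<H_1}G(x,x'+bl-j).$$
The pair $(x,x')$ determines $w$, and $x'\equiv ax\pmod b$. So $(x,x'+bl-j)$ takes each value with probability $O(Z^{-2}|b|^{-1})=O(Y^{1/6}N^{-2})$. The contribution is thus $O(Q^2Y^{1/6}J)$, where
$$J=\frac1{N^2}\sum_{m,n\in\Z}G(m,n)=\frac1{N^2}\iint|\hat A_h(\theta)|^2|\hat A_{ah}(\psi)|^2|D_H(d\theta-\psi)|^2\,d\theta\,d\psi.$$
This depends only on $(a,d,h)$. By Lemma \ref{kernel}(b),
$$\E_{|d|\le Y^2}J\ll Y^{-2}+\frac1N\int_{\M(\lfloor Y^2\rfloor,H)}|\hat A_h(\theta)|^2d\theta.$$
Parseval's formula in $h$ gives $\sum_h|\hat A_h(\theta)|^2\le\|\alpha\|_2^2\sup|\hat\alpha|^2\ll N^3Y^{-10}$. Since $N/H\ll Y^3$, we obtain
$$\E_h\E_dJ\ll Y^{-2}+Y^2N^2H^{-2}Y^{-10}\ll Y^{-2}.$$
Given the multiplicity of $(a,d)$, the contribution to \eqref{goal} is $O(Q^2Y^{1/3-2+o(1)})=O(Y^{-1/3+o(1)})$. This proves \eqref{goal}.
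\end{proof}

\subsection{The sifted model and the proof of Theorem \ref{cauchy}}

Put $\ell=\log X$, $Y=\ell^{200}$, $P=\ell^{2000/c_0}$, $V=\exp((\log\ell)^3)$ and $U=X/V$. Let $\nu$ and $\nu'$ be the measures on $\{0<v_1<v_2\}$ with weights $2X^{-2}\lambda(v_1)\lambda(v_2)$ and $2X^{-2}\lambda_P(v_1)\lambda_P(v_2)$. By the prime number theorem, $\nu$ is within $o(1)$ in total variation of the law of $(p,q)$. By (P2), $\nu'$ has mass $1+o(1)$.

\begin{lemma}\label{model}
Let $m$ be the first index with $q_m\ge U$. Under $\nu'$, the law of the word $(a_1,\dots,a_m)$ of $v_1/v_2$ is within $o(1)$ in total variation of its law under Lebesgue measure. Outside a set of mass $o(1)$, the later partial quotients have sum $o(\ell)$.
\end{lemma}
\begin{proof}
By \eqref{gap}, the words with $q_m\le U\sqrt V$ have total Lebesgue measure $1-o(1)$. Fix one, with cylinder $I$, and put $L=X/q_m\in[\sqrt V,V]$. It is carried by the vectors $\gamma_mw$, where $w$ lies in the triangle
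$$0<w_1<w_2,\qquad q_{m-1}w_1+q_mw_2\le X.$$
This triangle has area $X^2|I|/2\asymp L^2$. For squarefree $d$, the number of its points with $d\mid v_1v_2$ is the area times $\prod_{p\mid d}(1-(1-1/p)^2)$, up to $O(d^2L)$. The fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, at level $P^s$, gives the expected count with relative error $O(e^{-s})$ and remainder $O(P^{3s}L)$. Take $s=\log\ell$. The $\nu'$-mass is then $(1+o(1))|I|$, uniformly in the word.

If $w_1/w_2$ has a partial quotient above $\sqrt\ell$, then $w=\gamma'w'$, where $\gamma'$ is the matrix of a possibly empty word with denominator $q'\le L$, and $1\le w_1'\le w_2'/\sqrt\ell$, $w_2'\le L/q'$. At most $2q'$ words have denominator $q'$, so there are $O(L^2\ell^{-1/2}\log V)$ such $w$. Since $\lambda_P\ll\log\ell$, their mass is $o(|I|)$. For the other $w$, the partial quotients have sum $O(\sqrt\ell\log V)=o(\ell)$.
\end{proof}

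\begin{proof}[Proof of Theorem \ref{cauchy}]
Partial quotients with total sum $o(\ell)$ affect neither the limit of $\{\Xi_j\}$ nor that of $\sum1/\Xi_j$. So, by Lemma \ref{model}, the conclusions of Proposition \ref{leb} hold for the whole expansion of $v_1/v_2$ under $\nu'$.

Let $k$ be the first even index with $q_k\ge Y$. Fix a large $B$. Let $E$ be the event that the expansion continues beyond $k$, that $\gamma_k$ has entries in $[Y/B,BY]$, and that $a_1,\dots,a_k\le\sqrt\ell$. We have $k\ll\log\ell$ and $p_{k-1}\ge q_{k-1}/(a_1+1)$. Thus \eqref{kuz}, \eqref{gap} and Lemma \ref{model} give $\nu'(E)\ge1-O(B^{-1/2})-o(1)$.

Write $\lambda\otimes\lambda-\lambda_P\otimes\lambda_P=(\lambda-\lambda_P)\otimes\lambda+\lambda_P\otimes(\lambda-\lambda_P)$. Apply Proposition \ref{key} with $(B^2,BY)$ in place of $(B,Y)$, with $Z=\lceil X/Y\rceil$ and $\alpha=(\lambda-\lambda_P)/\ell$. The Fourier hypothesis holds by (P2). Take for $f$ the indicator of the matrices allowed by $E$, and for $g$ any function bounded by $1$ and supported on $w_1<w_2$. It follows that the images of $\nu|_E$ and $\nu'|_E$ under $v\mapsto w=\gamma_k^{-1}v$ differ in total variation by $O_B(\ell^2Y^{-1/48})=o(1)$.

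On $E$, passing from $v$ to $w$ deletes an even number of partial quotients, with sum $o(\ell)$. Letting $X\to\infty$ and then $B\to\infty$, we find that the two limits under $\nu$ are those under $\nu'$. Formula \eqref{hick} completes the proof.
\end{proof}

\section{Asymptotic study of $N(\Oo,X)$}

\subsection{First considerations: random products}

\begin{defi}
A finite set $\G\subset\SL(\Z)$ is $(T,\epsilon)$-thick if all entries of its elements lie in $[T^{1-\epsilon},T/2]$, if $|\G|\ge T^{2-\epsilon}$, and if the cones $g\R_{>0}^2$, $g\in\G$, are disjoint.
\end{defi}

Let $g_1,g_2,\dots$ be independent and uniform in such a set. The product $g_1\cdots g_k$ has entries in $[T^{(1-\epsilon)k},T^k]$, and it is balanced with a constant that depends only on $\G$. Because the cones are disjoint, it takes each value with probability at most $|\G|^{-k}\le T^{-(2-\epsilon)k}$. The same holds for its product with a fixed positive vector.

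Fix $g_0\in\SL(\Z)$ and a primitive vector $w_0$, both with positive entries. Put
$$v=g_0g_1\cdots g_nw_0,\qquad X=4\|g_0\|\|w_0\|T^n.$$
Then $X^{1-\epsilon}\ll v_1,v_2\le X$. Implied constants may now depend on $\G,g_0,w_0$. Let $C_r=\prod_{p\nmid r}(1-p^{-2})^{-1}$.

\begin{prop}\label{walk}
There is an absolute $\epsilon>0$ with the following property. For every $(T,\epsilon)$-thick set $\G$ there is $r_0$, depending only on $\G$, such that, as $n\to\infty$,
$$\E\,\lambda(v_1)\lambda(v_2)=C_{r_0}\Big(\frac{r_0}{\varphi(r_0)}\Big)^2\,\Pp\big((v_1v_2,r_0)=1\big)+o(1).$$
\end{prop}

Proposition \ref{indep} below provides an absolute constant $c_1$, valid for all $\epsilon\le1/100$. We take $\eta=\min(c_0,c_1)/200$ and $\epsilon=\eta/100$. The quantities $Q,H,\lambda^\sharp,\lambda^\flat$ are those of Lemma \ref{sharp}.

\subsection{Replacement of $\lambda$ by $\lambda^\sharp$}

\begin{lemma}\label{minor}
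We have $\E\,\lambda(v_1)\lambda(v_2)=\E\,\lambda^\sharp(v_1)\lambda^\sharp(v_2)+o(1)$.
\end{lemma}
\begin{proof}
Let $k=\lfloor\eta n\rfloor$, $\gamma=g_0\cdots g_k$ and $w=g_{k+1}\cdots g_nw_0$. Split according to $Y/2<\|\gamma\|\le Y$, where $Y$ is a power of $2$ with $X^{\eta(1-\epsilon)}\ll Y\ll T^k$. Take $Z=\lceil CX/Y\rceil$, with $C\ge1$ so large that $w\in[1,Z]^2$.

The difference to be estimated is the expectation of $\lambda^\flat\otimes\lambda+\lambda^\sharp\otimes\lambda^\flat$. By Lemma \ref{sharp}, Proposition \ref{key} applies to both terms after division by $X^{o(1)}$. The law of $\gamma$ is bounded by $T^{-(2-\epsilon)k}$, and the law of $w$ has $\ell^2$ norm at most $T^{-(1-\epsilon/2)(n-k)}$. Since $ZY^2\ll T^{n+k}$, the total is $O(X^{\epsilon-\eta(1-\epsilon)/48+o(1)})=o(1)$.
\end{proof}

\subsection{Study of a single level}

Let $\mathcal P$ be the set of primitive vectors of $\widehat\Z^2$, with its normalized Haar measure. For $x\in\R^2$ and $u\in\mathcal P$ put
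$$\Psi(x,u)=\prod_{i=1}^2\Big(\frac1H\sum_{x_i-H<m\le x_i}\lambda(m)\sum_{s\le Q}c_s(u_i-m)\Big).$$
Then $\lambda^\sharp(v_1)\lambda^\sharp(v_2)=\Psi(v,v)$. Let $\Pi_r$ be the conditional expectation given $u\bmod r$, and let $\Pi_r^*=\sum_{d\mid r}\mu(r/d)\Pi_d$. The latter is the orthogonal projection on the space $\mathcal N_r$ of functions of $u\bmod r$ that are orthogonal to all functions of $u\bmod d$, for $d\mid r$, $d<r$. Each term of $\Psi$ has period at most $Q^2$ in $u$, so $\Psi=\sum_{r\le Q^2}\Pi^*_r\Psi$.

\begin{lemma}\label{level}
Uniformly in $r,x,x',u$,
$$\Pi_r^*\Psi(x,u)\ll r^2\log^2X,\qquad\Pi_r^*\Psi(x,u)-\Pi_r^*\Psi(x',u)\ll r^2\log^2X\cdot\frac{1+\|x-x'\|}H.$$
For fixed $r$, we have $\Pi_r\Psi(v,v)=C_r(r/\varphi(r))^2\one_{(v_1v_2,r)=1}+o(1)$, uniformly over the values of $v$.
\end{lemma}
\begin{proof}
With respect to Haar measure on $\widehat\Z^2$, the uniform law on the primitive $u'\equiv u\pmod r$ has density $C_rr^2\one_{u'\equiv u\,(r)}\sum_{(d,r)=1}\mu(d)\one_{d\mid u_1'}\one_{d\mid u_2'}$. Hence
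$$\Pi_r\Psi(x,u)=C_r\sum_{(d,r)=1}\frac{\mu(d)}{d^2}\prod_{i=1}^2\Big(\frac1H\sum_{x_i-H<m\le x_i}\lambda(m)\sum_{s\mid rd,\ s\le Q}c_s(u_{i,d}-m)\Big),$$
where $u_{i,d}\equiv u_i\pmod r$ and $u_{i,d}\equiv0\pmod d$. Here $m$ is a prime larger than $Q$. By multiplicativity the innermost sum is at most $r\tau(d)$ in absolute value, $\tau$ being the divisor function. This gives both bounds for $\Pi_r$, and then for $\Pi_r^*$.

If $rd\le Q$, the innermost sum is $rd\,\one_{m\equiv u_{i,d}\,(rd)}$. It equals $r\one_{m\equiv u_i\,(r)}$ for $d=1$ and vanishes for $d>1$. For fixed $r$ the terms with $rd>Q$ contribute $o(1)$. The term $d=1$ is evaluated by (P4).
\end{proof}

\subsection{Independence of the residue and the size}

The function $\Psi(x,u)$ may oscillate in $x$. We therefore need the residue of $v$ to be equidistributed even when its size is prescribed.

\begin{prop}\label{indep}
There is an absolute $c_1>0$ with the following property. If $\epsilon\le1/100$, there is $r_1$, depending only on $\G$, such that
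$$\E\big[F(v)\,v_2^{it}\mid g_1,\dots,g_{\lfloor n/2\rfloor}\big]\ll K^{-10},\qquad K=r(1+|t|)\log X,$$
whenever $r>r_1$, $F\in\mathcal N_r$, $|F|\le1$, $t\in\R$ and $K\le X^{c_1}$.
\end{prop}

We first treat a single block. The two cases below adapt the multiplicity argument of \cite{SX,Ga,BGS2} and the oscillation argument of Dolgopyat \cite{Do}. Put $(\rho(g)F)(u)=F(gu)$. These operators are unitary on $\mathcal N_r$.

\begin{lemma}\label{block}
Let $\epsilon\le1/100$. There is $r_1\ge T$, depending only on $\G$, with the following property. Let $r>r_1$, $t\in\R$ and $R=r(1+|t|)$. There is a product $h$ of at most $3\log R/\log T$ independent letters of $\G$ such that, for all positive vectors $x,y$, the operator $M=\E[(x^{\mathsf T}hy)^{it}\rho(h)]$ has norm at most $R^{-1/100}$ on $\mathcal N_r$.
\end{lemma}
\begin{proof}
Constants in this proof depend only on $\G$.

$\bullet$ \emph{The case $|t|\le r^{30}$.} Let $\pi$ be an irreducible constituent of $\mathcal N_r$ under $\SL(\Z/r)$. For $d\mid r$, the kernel of reduction modulo $d$ is transitive on the primitive vectors of each class modulo $d$. So $\pi$ factors through no proper divisor of $r$. Write $\pi=\bigotimes_{p^e\|r}\pi_p$ and $\mathsf u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The conjugates of $\mathsf u^{p^{e-1}}$ generate the kernel of $\SL(\Z/p^e)\to\SL(\Z/p^{e-1})$, so $\pi_p(\mathsf u)$ has an eigenvalue of order $p^e$. Conjugation by diagonal matrices then produces at least $\varphi(p^e)/4$ distinct eigenvalues. Thus $\dim\pi\ge r^{1-o(1)}$.

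Let $h$ have length $k$, the least integer with $T^k\ge r^2$, and let $h'$ be an independent copy. Lemma \ref{count}(c) gives $\Pp(h\equiv h'\bmod r)\ll r^{-3+4\epsilon+o(1)}$. By Plancherel's formula on $\SL(\Z/r)$,
$$\|M\|_{\rm op}^2\le\frac{r^3}{\min\dim\pi}\,\Pp(h\equiv h'\bmod r)\ll r^{-1+4\epsilon+o(1)}.$$
So $\|M\|_{\rm op}\le r^{-1/3}\le R^{-1/100}$ for large $r$.

$\bullet$ \emph{The case $|t|>r^{30}$.} Let $h=h'h''$, where each factor has length $k$, the least integer with $T^{2(1-\epsilon)k}\ge|t|$. Put $x'=h'^{\mathsf T}x$, $y'=h''y$, $\xi=x'_2/x'_1$ and $\zeta=y'_2/y'_1$. Then
$$x^{\mathsf T}hy=x_1'y_1'(1+\xi\zeta),$$
and $\xi,\zeta$ lie in a compact interval $I\subset(0,\infty)$ that depends only on $\G$.

The number $\zeta$ lies between the slopes of the columns of $h''$, and these differ by at most $1/|t|$. If $\zeta$ is in a given interval of length $1/|t|$, the first column of $h''$ lies in a sector of area $O(T^{2k}/|t|)$. By Lemma \ref{count}(a), this has probability $O(T^{\epsilon k}/|t|)=O(|t|^{-1+\epsilon})$. The same holds for $\xi$.

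For $|\omega|\le1$ let $G(s)=\E[\omega(h'')(1+s\zeta)^{it}]$. With $\zeta'$ an independent copy of $\zeta$, the first derivative test gives
$$\int_I|G|^2\le\E\Big|\int_I\Big(\frac{1+s\zeta}{1+s\zeta'}\Big)^{it}ds\Big|\ll\E\min\Big(1,\frac1{|t||\zeta-\zeta'|}\Big)\ll|t|^{-1+\epsilon}\log|t|.$$
Since $|G|\le1$ and $G'\ll|t|$, we have $\sup_{I'}|G|^2\ll|t|\int_{I'}|G|$ on intervals $I'\subset I$ of length $1/|t|$. Therefore
$$\E|G(\xi)|^2\ll|t|^\epsilon\int_I|G|\ll|t|^{-1/2+2\epsilon}.$$
Split $M$ according to the at most $r^6$ values of $(h',h'')$ modulo $r$. Each coefficient is bounded by some $\E|G(\xi)|$. Hence $\|M\|_{\rm op}\ll r^6|t|^{-1/4+\epsilon}\le|t|^{-1/25}$, which suffices for large $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{indep}]
Let $J=\lceil1100\log K/\log R\rceil$. In the second half of the word choose $J$ blocks $h_1,\dots,h_J$ as in Lemma \ref{block}. Separate them by gaps of $\lceil11\log K/\log T\rceil$ letters. The number of letters used, multiplied by $\log T$, is $O((\log K)^2/\log R)$ with an absolute constant. This is $O(c_1\log X)$ if $R\ge\log X$, and $O((\log\log X)^2)$ otherwise. So the blocks fit if $c_1$ is small and $n$ is large.

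Condition on all other letters, so that $v=A_0h_1A_1\cdots h_JA_Jw_0$. For $0<j<J$, the matrix $A_j$ has determinant $1$ and entries at least $K^{10}$. Entry by entry, it therefore equals a positive rank one matrix $y_jx_{j+1}^{\mathsf T}$ up to a factor $1+O(K^{-20})$. Let $x_1^{\mathsf T}$ be the second row of $A_0$, and let $y_J=A_Jw_0$. All entries are positive, so
$$v_2^{it}=\prod_{j=1}^J(x_j^{\mathsf T}h_jy_j)^{it}+O(|t|JK^{-20}).$$
Up to this error, the conditional expectation is the value at $w_0$ of $\rho(A_J)M_J\cdots\rho(A_1)M_1\rho(A_0)F$, where each $M_j$ is as in Lemma \ref{block}. There are at most $r^2$ primitive vectors modulo $r$, so this value is at most $rR^{-J/100}\le K^{-10}$.
\end{proof}

\subsection{Proof of Proposition \ref{walk}}

Take $r_1$ to be an integer and $r_0=r_1!$. Then $\sum_{r\mid r_0}\Pi_r^*=\Pi_{r_0}$, and every $r\nmid r_0$ exceeds $r_1$. By Lemmas \ref{minor} and \ref{level} it remains to prove
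\begin{equation}\label{rest}
\sum_{r_1<r\le Q^2}|\E\,\Pi_r^*\Psi(v,v)|=o(1).
\end{equation}
Condition on $g_1,\dots,g_{\lfloor n/2\rfloor}$. This confines $v_1/v_2$ to an interval of length $O(X^{-1+\epsilon})$. So $v_1=\sigma v_2+O(X^\epsilon)$ for a fixed $\sigma\asymp1$. Put
$$\Phi(s,u)=\Pi_r^*\Psi((\sigma e^s,e^s),u).$$
This function vanishes unless $0\le s\le\log2X$. By Lemma \ref{level},
$$\Pi_r^*\Psi(v,v)=\Phi(\log v_2,v)+O\big(r^2X^\epsilon H^{-1}\log^2X\big),$$
$$\Phi(s,u)-\Phi(s',u)\ll r^2\big(Q^2|s-s'|+H^{-1}\big)\log^2X.$$
Fix a Schwartz function of integral $1$ with frequencies in $[-1,1]$. Rescale it to width $Q^{-9}$ and convolve $\Phi$ with it in $s$. We obtain
$$\Phi(s,u)=\int_{|t|\le Q^9}F_t(u)e^{its}dt+O(r^2Q^{-7}\log^2X),$$
with $F_t\in\mathcal N_r$ and $F_t\ll r^2\log^3X$. Both error terms have sum $o(1)$ over $r\le Q^2$. In the integral we have $K\le Q^{12}\le X^{c_1}$, so Proposition \ref{indep} bounds its contribution by $O(r^{-8}\log^{-7}X)$. This proves \eqref{rest}. \qed

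\subsection{Return to $\Oo$ and proof of Theorem \ref{thin}}

Let $\delta_0=1-\epsilon/2$ and $\delta=\delta(S)>\delta_0$. Fix $\delta'\in(\delta_0,\delta)$.

$\bullet$ \emph{A positive basis.} The stabilizer of a real line in $\SL(\Z)$ has $O(R)$ elements of norm at most $R$. By the divisor bound, $R^{1+o(1)}$ bounds the number of non-hyperbolic elements of norm at most $R$. As $\delta>1/2$, the monoid $S$ fixes no line and contains a hyperbolic element $h$. Squaring it if necessary, we have
$$h^k=\Lambda^kxy^{\mathsf T}+O(\Lambda^{-k}),\qquad\Lambda>1,\quad y^{\mathsf T}x=1,$$
where $x$ and $y$ have irrational slopes. Two consecutive convergents to the direction of $x$, taken far enough, form the columns of a matrix $h_0\in\mathrm{GL}_2(\Z)$ for which $h_0^{-1}x$ and $y^{\mathsf T}h_0$ are positive.

$\bullet$ \emph{A thick set.} Each of the sets $Sx$ and $S^{\mathsf T}y$ spans $\R^2$. So there are four pairs $(f,f')\in S^2$ such that every $g$ satisfies $|y^{\mathsf T}fgf'x|\gg\|g\|$ for one of them. Fix $k_0$ large. For $g\in S$ and such a pair, let $g^\circ=h^{k_0}fgf'h^{k_0}\in S$. Then one of the matrices $\pm h_0^{-1}g^\circ h_0$ has positive entries, all $\asymp\|g\|$.

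Fix $\delta''\in(\delta',\delta)$. For arbitrarily large $R$ we obtain in this way $\gg R^{2\delta''}$ positive matrices with entries $\asymp R$. Their cones have angle $\asymp R^{-2}$. By Lemma \ref{count}(a) each cone meets $O(1)$ others, so we can select a positive proportion with disjoint cones. Call the selection $\G$, and let $T$ be twice its largest entry. For large $R$, the set $\G$ is $(T,\epsilon)$-thick and $|\G|\ge T^{2\delta'}$. Let $r_0$ be given by Proposition \ref{walk}.

$\bullet$ \emph{The local condition.} Since $k_0$ is large, each row of $h^{k_0}h_0$ has two nonzero entries of the same sign. Change the signs of the rows, and swap them if necessary, to get $g_0\in\SL(\Z)$ with positive entries.

By admissibility choose $s\in S$ such that both coordinates of $sv_0$ are coprime to $r_0$. We have $y^{\mathsf T}sv_0\ne0$. So for large $k$ one of the vectors $w_0=\pm h_0^{-1}h^ksv_0$ is positive. We choose such a $k$ with $h^{k_0+k}\equiv I\pmod{r_0}$.

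Write $g_i=\pm h_0^{-1}g_i^\circ h_0$ with $g_i^\circ\in S$. Up to signs and order, the coordinates of $v=g_0g_1\cdots g_nw_0$ are those of
$$h^{k_0}g_1^\circ\cdots g_n^\circ h^ksv_0\in\Oo.$$
They are coprime to $r_0$ whenever $g_1\cdots g_n\equiv I\pmod{r_0}$. This is a return event for a random walk on a finite group. Its probability has a positive limit as $n$ runs through the multiples of the period.

For these $n$, Proposition \ref{walk} shows that $v_1$ and $v_2$ are both prime with probability $\gg n^{-2}$. Distinct words give distinct vectors $v$. Hence $\Oo$ has $\gg T^{2\delta'n}/n^2$ prime points of norm $O(T^n)$. These $n$ form an arithmetic progression, so $N(\Oo,X)\gg X^{2\delta'}/\log^2X$ for all large $X$. Letting $\delta'\to\delta$ gives the bound. Finally, an algebraic curve has $O(X)$ integer points of norm at most $X$, and $2\delta>1$. The prime points are therefore Zariski dense. \qed

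\begin{proof}[Proof of Corollary \ref{zar}]
Let $S$ consist of the products of an even number of matrices $\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$ with $1\le a\le M$, and let $v_0=(0,1)$. The number of fractions with denominator at most $X$ and partial quotients at most $M$ is $\asymp X^{2\delta_M}$, and $\delta_M\to1$ (see \cite{He,BK2}). This gives the upper bound and shows that $\delta(S)=\delta_M$. The orbit contains the Fibonacci vectors $(F_{2k},F_{2k+1})$. Modulo any $r$ these are periodic and include $(F_{-2},F_{-1})=(-1,1)$. So the orbit is admissible, and Theorem \ref{thin} applies once $\delta_M>\delta_0$.
\end{proof}

\section{Conclusion}

We have shown that an admissible orbit of a monoid with exponent $\delta>\delta_0$ contains at least $X^{2\delta-o(1)}$ points of norm at most $X$ with two prime coordinates. Theorem \ref{cauchy} says that primality does not change the typical law of the cusp excursions. Corollary \ref{zar} says that, for large $M$, it does not change the exponent of the event that no partial quotient exceeds $M$.

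The conjecture of Bourgain, Gamburd and Sarnak is not proved here for $\delta\le\delta_0$, and we have not computed $\delta_0$. The restriction enters in Lemma \ref{minor}, where the saving of Proposition \ref{key} must pay for the sparseness of the orbit. A related question is whether three or more linear forms can be made prime simultaneously on a thin orbit. Our approach would then need a version of Proposition \ref{key} for products of more than two functions.

\end{document}
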